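\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Proj}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}

\title[Generic Torelli for complete intersections]{The generic Torelli theorem for complete intersections of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C34, 14D07, 14M10}

\begin{document}
\maketitle

\begin{abstract}
We prove that in each projective space, for all but finitely many multidegrees, a very general complete intersection of dimension at least two is determined by its rational Hodge structure. It suffices that one of the degrees be large. The proof uses the Jacobian module of the complete intersection and a version of Donagi's symmetrizers defined only on subspaces of small codimension. We show that such a symmetrizer is a ratio of two linear forms.
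\end{abstract}

The generic Torelli problem asks whether a very general member of a family of projective manifolds is determined by its Hodge structure. For hypersurfaces the answer is due to Donagi \cite{Do}, Cox and Green \cite{CG} and Voisin \cite{Vo}; see also \cite{LZ} for quartics.

\begin{thm}\label{thm_hyp}
Except for finitely many pairs $(n,d)$ with $n\ge2$ and $d\ge3$, a very general hypersurface of dimension $n$ and degree $d$ is determined, among smooth hypersurfaces of that dimension and degree, by the Hodge structure on $H^n(X,\Q)_\prim$.
\end{thm}

We prove a counterpart in arbitrary codimension. The type $(d_1,\dots,d_c)$ of a complete intersection is always written with $2\le d_1\le\dots\le d_c$.

\begin{thm}\label{thm_main}
For every $N$ there is an integer $d_0(N)$ with the following property. Let $X\subset\Proj^{N-1}$ be a very general complete intersection of dimension $n\ge2$ and type $(d_1,\dots,d_c)$, with $d_c\ge d_0(N)$. If $X'\subset\Proj^{N-1}$ is a smooth complete intersection of the same type and
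$$H^n(X',\Q)_\prim\simeq H^n(X,\Q)_\prim$$
as Hodge structures, then $X'\simeq X$.
\end{thm}

In particular, in each projective space the period map is generically injective for all but finitely many types of dimension at least two.

Infinitesimal Torelli for complete intersections of general type goes back to Peters \cite{Pe} and Usui \cite{Us}, and it implies that the period map has finite fibres, see \cite{JL}. Generic injectivity was known in special cases. Terasoma \cite{Te} studied intersections of hypersurfaces of equal degree, and Konno \cite{Ko} proved variational Torelli theorems under numerical conditions on the type. Green \cite{Gr} treated sufficiently ample hypersurfaces in a fixed variety with very ample canonical bundle, which corresponds to taking $d_c$ very large compared with the other degrees. Theorem \ref{thm_main} requires no relation between the degrees. To our knowledge it is the first result covering all but finitely many types in each projective space. It says nothing about the remaining types, which include the Fano and Calabi--Yau ones, and we do not compute $d_0(N)$.

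Here is the idea. Let $A$ be the coordinate ring of $X$, let $M$ be its Jacobian module, and write $K_X=\Oc(\kappa)$. The infinitesimal variation of Hodge structure contains the multiplication $A_\kappa\times M_0\to M_\kappa$. Donagi's method would take the symmetrizers of this map in order to reach $M_{-\kappa}$. But $M_{-\kappa}=0$ as soon as $\kappa>d_c$, for instance for surfaces of type $(d,d+1,d+2)$ in $\Proj^5$. Instead we observe that a ratio of linear forms on $X'$ acts on subspaces of $A_\kappa$ and $M_0$ of relative codimension $O(1/d_c)$, and that the two actions satisfy the symmetrizer identity. We show that every such pair of maps comes from a ratio of linear forms on $X$. This identifies the two ambient spaces, and then the two Jacobian modules.

Subspaces of multiples of a linear form were used by Voisin \cite{Vo} to prove a rigidity statement for hypersurfaces. We use growth estimates for Hilbert functions in the manner of Otwinowska \cite{Ot}, and we differentiate families of divisors as in \cite{EKL}.

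The first section describes the Jacobian module, and the second collects the inequalities we need. The third shows that this module has no torsion in low degree. The fourth determines the symmetrizers, and the last one proves Theorem \ref{thm_main}.

\section{The Jacobian module, its socle and its annihilator}

Let $S=\C[x_1,\dots,x_N]$, $V=S_1$ and $W=\bigoplus_iS_{d_i}$. Let $f=(f_1,\dots,f_c)\in W$ define a smooth complete intersection $X$ of dimension $n=N-1-c\ge2$. We put
$$A=S/(f_1,\dots,f_c),\qquad h(k)=\dim A_k,\qquad \kappa=\sum d_i-N,\qquad d=d_c.$$
Let $F=\bigoplus_iA(d_i)$, with basis $y_i$ of degree $-d_i$. A \emph{vector field of degree $b$} is a derivation $v=\sum v_j\,\partial/\partial x_j$ with $v_j\in S_{b+1}$. It gives an element $v(f)=\sum v(f_i)y_i$ of $F_b$. The Euler field $\xi$ satisfies $\xi(f)=0$ in $F$.

\begin{defn}
The \emph{Jacobian module} of $X$ is $M=F/J$, where $J$ is the submodule of all the $v(f)$.
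\end{defn}

Note that $M_b=F_b$ for $b\le-2$. With $\mathcal V=\Oc_X(1)^N$ and $\mathcal N=\bigoplus\Oc_X(d_i)$, the Jacobian matrix and the Euler field give exact sequences
$$0\to\Sigma\to\mathcal V\to\mathcal N\to0,\qquad 0\to\Oc_X\to\Sigma\to T_X\to0.$$
Here $\Sigma$ has rank $n+1$ and determinant $\Oc_X(-\kappa)$. Since $H^i(\Oc_X(b))=0$ for $0<i<n$, we have
$$M_b=H^1(\Sigma(b))\subset H^1(T_X(b)).$$
Thus $M_0$ is the image of the Kodaira--Spencer map $W\to H^1(T_X)$, while $A_\kappa=H^{n,0}(X)$ and $M_\kappa\subset H^1(\Omega^{n-1}_X)$. By \cite{Gri}, the multiplication
\begin{equation}\label{eq_mult}
A_\kappa\otimes M_0\to M_\kappa
\end{equation}
is the first component of the differential of the period map.

The next two lemmas are forms of the duality for the Jacobian rings of \cite{Te,Ko}. We prove them in the form we need. Write $H^p_*(\mathcal F)=\bigoplus_bH^p(\mathcal F(b))$, and consider for $1\le p\le n$ the exact complex
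$$0\to\Lambda^p\Sigma\to\Lambda^p\mathcal V\to\Lambda^{p-1}\mathcal V\otimes\mathcal N\to\dots\to\Sym^p\mathcal N\to0.$$
All its terms but the first are sums of line bundles $\Oc_X(b)$, and the cokernel of the last map on sections is $\Sym^p_AM$. Splitting it into short exact sequences, we get
\begin{gather}
\Sym^p_AM\simeq H^p_*(\Lambda^p\Sigma)\quad\text{for }p<n,\label{eq_sym1}\\
\Sym^n_AM\simeq\ker\bigl(H^n_*(\Lambda^n\Sigma)\to H^n_*(\Lambda^n\mathcal V)\bigr).\label{eq_sym2}
\end{gather}

\begin{lemma}\label{lem_socle}
The graded dual of $M$ is generated by at most $2^N$ linear forms $\lambda_\alpha:M_{\sigma_\alpha}\to\C$, with
$$2\kappa\le\sigma_\alpha\le2\kappa+(n-1)d.$$
In particular $M_b=0$ for $b>2\kappa+(n-1)d$. Moreover, if $z\in M_b$ satisfies $S_lz=0$, where $l\ge0$ and $b+l\le2\kappa$, then $z=0$.
\end{lemma}

\begin{proof}
By Serre duality, $M_b^*=H^{n-1}(\Sigma^*(m))$ with $m=\kappa-b$. Contraction with $\xi$ gives maps
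$$H^{n-1}(\Lambda^2\Sigma^*(m))\to H^{n-1}(\Omega^1_X(m))\to H^{n-1}(\Sigma^*(m)),$$
and we claim that the composite is surjective. The second map is surjective because $H^{n-1}(\Oc_X(m))=0$. The first comes from the sequence
$$0\to\Omega^2_X(m)\to\Lambda^2\Sigma^*(m)\to\Omega_X^1(m)\to0,$$
whose terms are sheaves of forms of weight $m$ on the punctured cone over $X$. If $m\ne0$, Cartan's formula shows that $\omega\mapsto \mathrm d\omega/m$ is a $\C$-linear splitting, so the first map is surjective. If $m=0$, its image is the kernel of the cup product $H^{n-1}(\Omega^1_X)\to H^n(\Omega^2_X)$ with the hyperplane class. For $n\ge3$ the target vanishes. For $n=2$ the kernel is complementary to the hyperplane class, which maps to zero in $H^1(\Sigma^*)$. This proves the claim.

Now $\Lambda^2\Sigma^*\simeq\Lambda^{n-1}\Sigma(\kappa)$. So by \eqref{eq_sym1} we get surjections $(\Sym_A^{n-1}M)_{2\kappa-b}\to M_b^*$, compatible with the action of $A$. We take for $\lambda_\alpha$ the images of the monomials $y^\alpha$ with $|\alpha|=n-1$, so that $\sigma_\alpha=2\kappa+\sum\alpha_id_i$. The last assertion holds because $\sigma_\alpha-b\ge l$ for all $\alpha$.
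\end{proof}

\begin{lemma}\label{lem_ann}
For $e\ge0$, the space $\{z\in A_{\kappa+e}\mid zM=0\}$ has dimension at most $2^Nh(e)$.
\end{lemma}

\begin{proof}
The surjection $\Lambda^n\Sigma\to\Lambda^nT_X=\Oc_X(-\kappa)$ induces a surjection
$$H^n(\Lambda^n\Sigma(\kappa-e))\to H^n(\Oc_X(-e))=A_{\kappa+e}^*.$$
By \eqref{eq_sym2}, the image of $(\Sym^n_AM)_{\kappa-e}$ in $A_{\kappa+e}^*$ has codimension at most
$$\dim H^n(\Lambda^n\mathcal V(\kappa-e))=\tbinom Nn\,h(e-n)\le 2^Nh(e).$$
An element $z$ which kills $M$ also kills $\Sym^n_AM$, so it is orthogonal to this image.
\end{proof}

\section{Inequalities satisfied by the Hilbert functions}

\begin{lemma}\label{lem_growth}
Let $B$ be a graded quotient of $S$ and let $1\le k\le l$.
\begin{enumerate}
\item[(a)] We have $k\dim B_k\le(k+N-1)\dim B_{k-1}$. Consequently $\dim B_l\le(l/k)^{N-1}\dim B_k$.
\item[(b)] If $B$ is Cohen--Macaulay of dimension $r+1\ge2$, then
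$$\dim B_k\le\Bigl(\frac{k+N}{l+N}\Bigr)^r\dim B_l.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Passing to an initial ideal, we may assume that $B$ has a basis of monomials. Let each basis monomial $x^\beta$ of degree $k$ give weight $\beta_i$ to $x^\beta/x_i$, for every $i$. It gives out total weight $k$, and a monomial of degree $k-1$ receives at most $k+N-1$.

(b) The ring $B$ is free over a polynomial ring in $r+1$ linear forms. A generator of degree $a\le k$ contributes $\binom{k-a+r}r$ to $\dim B_k$ and $\binom{l-a+r}r$ to $\dim B_l$, and these two numbers satisfy the inequality.
\end{proof}

From now on $N$ is fixed and $d$ is large. The symbols $O$ and $o$ refer to $d\to\infty$, and \emph{the estimates they express depend only on $N$}. We have $d-N\le\kappa\le Nd$. Put
$$H=h(d),\qquad\Delta(k)=h(k)-h(k-1).$$
The function $\Delta$ is the Hilbert function of the quotient of $A$ by a linear form, a Cohen--Macaulay ring of dimension $n\ge2$. So $\Delta$ is nondecreasing, and Lemma \ref{lem_growth} gives, for $1\le k\le l$,
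\begin{gather}
\Bigl(\frac kl\Bigr)^{N-1}h(l)\le h(k)\le\Bigl(\frac{k+N}{l+N}\Bigr)^2h(l),\label{eq_h}\\
\Delta(k)\le\frac Nk\,h(k),\qquad\Delta(k)\le\frac{k+N}{l+N}\,\Delta(l).\label{eq_delta}
\end{gather}
In particular $H\to\infty$, and $h(k)$ is comparable to $H$ when $k$ is comparable to $d$. Also
\begin{equation}\label{eq_small}
\Delta(\kappa)=O(H/d),\qquad\sum_i\Delta(d_i)=O(H/d).
\end{equation}

\begin{lemma}\label{lem_diff}
Let $Z\subset A_m$ be a subspace with $\dim Z<h(j)$. Then $Z\cap x^jA=0$ for general $x\in V$.
\end{lemma}

\begin{proof}
The set of $[x]\in\Proj V$ with $Z\cap x^jA\ne0$ is closed. Suppose it is all of $\Proj V$. Since $h$ is nondecreasing, we may take $j$ maximal with this property. On a small open subset of $V$, choose $b(x)\in A_{m-j}\setminus\{0\}$ depending holomorphically on $x$, with $x^jb(x)\in Z$. Fix a general $x$ in this subset. Then $A/(x)$ is a domain by Bertini's theorem, and $b(x)\notin(x)$ by maximality of $j$.

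For $w\in V$ and $0\le i\le j$, the $i$-th derivative at $t=0$ of $(x+tw)^jb(x+tw)$ belongs to $Z$. It is congruent to
$$\frac{j!}{(j-i)!}\,x^{j-i}w^i\,b(x)\pmod{x^{j-i+1}}.$$
The powers $w^i$ span $S_i$. Hence $(Z\cap x^{j-i}A)/(Z\cap x^{j-i+1}A)$ has dimension at least $\Delta(i)$. Summing over $i$ gives $\dim Z\ge h(j)$, a contradiction.
\end{proof}

\section{Absence of torsion of low degree in the Jacobian module}

Put $\eta=1/(4N+8)$ and $B=S/(f_1,\dots,f_{c-1})$. For general $f_1,\dots,f_{c-1}$, the ring $B$ is factorial by the Grothendieck--Lefschetz theorem, and $(x_1,x_2)\subset B$ is a prime ideal of height two.

\begin{lemma}\label{lem_fields}
For $d$ large and $f$ general, the following holds. Let $\mathfrak p\subset B$ be either $(x_1,x_2)$ or a prime ideal generated by one form of degree at most $\eta d$. Let $v$ be a vector field of degree $b\le\eta d$ such that $v(f_c)\in\mathfrak p+(f_c)$ in $B$. Then $v$ is congruent modulo $\mathfrak p$ to a multiple of $\xi$.
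\end{lemma}

\begin{proof}
We fix $f_1,\dots,f_{c-1}$ and count the $f_c\in S_d$ for which the statement fails. The ring $D=B/\mathfrak p$ is a Cohen--Macaulay domain of dimension at least $2$. The hypothesis says that, for some $\mu\in D_b$, the form $f_c$ lies in the kernel of
$$L:S_d\to D_{d+b},\qquad L(\varphi)=v(\varphi)-\mu\varphi.$$
Suppose that $v$ is not a multiple of $\xi$ modulo $\mathfrak p$. As $D$ has depth at least $2$, some $w=x_iv_j-x_jv_i$ is nonzero in $D$. For $\varphi\in S_{d-1}$ we have
$$x_iL(x_j\varphi)-x_jL(x_i\varphi)=w\varphi.$$
So $L$ has rank at least $\frac12\dim D_{d-1}$.

Fix $b$ and, when $\mathfrak p=(g)$, fix $e=\deg g$. This fixes the Hilbert function of $D$. The ideal $(g)$ depends on $\dim B_e-1=\dim D_e$ parameters. So the triples $(\mathfrak p,\,v\bmod\mathfrak p,\,\mu)$ depend on at most $(N+2)\dim D_{\lfloor\eta d\rfloor+1}$ parameters. By Lemma \ref{lem_growth}(b), this number is at most $(\frac14+o(1))\dim D_{d-1}$, which is less than the rank of $L$. Hence the kernels of all the maps $L$ lie in a proper subvariety of $S_d$.
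\end{proof}

\begin{defn}
We call $f$ \emph{admissible} if every subfamily of $(f_1,\dots,f_c)$ defines a smooth complete intersection, the ring $A$ is factorial, and the conclusion of Lemma \ref{lem_fields} holds.
\end{defn}

For $d$ large, a very general $f$ is admissible. Indeed $A$ is factorial when $\operatorname{Pic}X$ is generated by $\Oc_X(1)$. This is always so for $n\ge3$, and it is so for very general $X$ when $n=2$ and $\kappa>0$, by the Noether--Lefschetz theorem \cite{De}. \emph{In the rest of this section and in the next, $f$ is admissible and $d$ is large.}

\begin{prop}\label{prop_torsion}
\leavevmode
\begin{enumerate}
\item[(a)] Let $g\in A_e$ be nonzero and let $z\in M_b$, with $e\le\eta d$ and $b+e\le\eta d$. If $gz=0$, then $z=0$.
\item[(b)] Let $u_1,u_2\in M_b$ with $b\le0$. If $x_2u_1=x_1u_2$, then $u_1=x_1m$ and $u_2=x_2m$ for some $m\in M_{b-1}$.
\end{enumerate}
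\end{prop}

\begin{proof}
(a) Lifting $g$ to $B$ and factoring it, we reduce to the case where $g$ is prime in $B$. Lift $z$ to $\tilde z\in F$ and write $g\tilde z=v(f)$. The last coordinate gives $v(f_c)\in(g,f_c)$ in $B$. So $v=\mu\xi+gv'$ over $B$, by Lemma \ref{lem_fields}. Then $g(\tilde z-v'(f))=0$ in $F$, and $\tilde z=v'(f)\in J$.

(b) In the same way, we write $x_1\tilde u_2-x_2\tilde u_1=v(f)$ and find $v=\mu\xi+x_1v'-x_2v''$ over $B$. Thus $x_1(\tilde u_2-v'(f))=x_2(\tilde u_1-v''(f))$ in $F$. We conclude because $x_1$ and $x_2$ are coprime in $A$.
\end{proof}

We next study elements killed by a subspace of small codimension.

\begin{lemma}\label{lem_killed}
Let $E\subset A_l$ be a subspace of codimension $\delta$. Assume that $l\ge d/(12N)$, $b\ge-d$ and $b+l\le2\kappa$. Then $\{z\in M_b\mid Ez=0\}$ has dimension $O(\delta)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_socle}, $z$ is determined by the linear forms $g\mapsto\lambda_\alpha(gz)$ on the spaces $A_{\sigma_\alpha-b}$, and $l\le\sigma_\alpha-b=O(d)$. If $Ez=0$, these forms vanish on the ideal generated by $E$. By Lemma \ref{lem_growth}(a) applied to $A/(E)$, this ideal has codimension $O(\delta)$ in degree $\sigma_\alpha-b$.
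\end{proof}

\begin{prop}\label{prop_nondeg}
There is $\varepsilon>0$, depending only on $N$, with the following property. If $0\le t\le\varepsilon d$ and $E\subset A_{\kappa-t}$ has codimension at most $\varepsilon H$, then no nonzero element of $M_t$ is killed by $E$.
\end{prop}

\begin{proof}
Take $\varepsilon\le\eta/2$ and $p=\lfloor\eta d/2\rfloor$. If $z\in M_t$ is killed by $E$, so is $A_pz\subset M_{t+p}$. Lemma \ref{lem_killed} gives $\dim A_pz=O(\varepsilon H)$, whereas $h(p)\ge(\eta/3)^{N-1}H$ by \eqref{eq_h}. So for $\varepsilon$ small enough, some nonzero $g\in A_p$ kills $z$. Then $z=0$ by Proposition \ref{prop_torsion}(a).
\end{proof}

\begin{prop}\label{prop_error}
Let $T\subset M_0$ be a subspace of codimension $\delta$, and let $0\le e\le d/2$. The space
$$Z_e=\{z\in A_{\kappa+e}\mid zT=0\text{ in }M_{\kappa+e}\}$$
has dimension $O(\delta+h(e))$.
\end{prop}

\begin{proof}
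Call an index $i$ \emph{large} if $d_i\ge d/(12N)$, and \emph{small} otherwise. The subspace $E_i=\{g\in A_{d_i}\mid gy_i\in T\}$ has codimension at most $\delta$, and it kills $zy_i\in M_{\kappa+e-d_i}$ for every $z\in Z_e$. So by Lemma \ref{lem_killed},
$$Z'=\{z\in Z_e\mid zy_i=0\text{ in }M\text{ for all large }i\}$$
has codimension $O(\delta)$ in $Z_e$. By Lemma \ref{lem_ann}, it remains to show that $Z'M=0$. This is clear if no index is small.

Otherwise, let $X_0$ be the smooth complete intersection defined by the $f_j$ with $j$ small. The quotient of $M$ by the $y_i$ with $i$ large is a quotient of the Jacobian module of $X_0$. By Lemma \ref{lem_socle} for $X_0$, it vanishes in degrees greater than $2N\cdot d/(12N)=d/6$. Hence each $z\in Z'$ kills $M_b$ for $b=\lfloor d/6\rfloor+1$. For $j$ small this gives $S_{b+d_j}\,zy_j=0$ in $M_{\kappa+e+b}$. Since $\kappa+e+b\le2\kappa$, Lemma \ref{lem_socle} for $X$ gives $zy_j=0$.
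\end{proof}

\section{Symmetrizers defined on subspaces of small codimension}

\begin{defn}
Let $U\subset A_\kappa$ and $T\subset M_0$ be subspaces. A \emph{symmetrizer on $(U,T)$} is a pair of linear maps $q:U\to A_\kappa$ and $q^*:T\to M_0$ such that
\begin{equation}\label{eq_symm}
q(a)\,u=a\,q^*(u)\quad\text{in }M_\kappa,\qquad\text{for all }a\in U,\ u\in T.
\end{equation}
\end{defn}

\begin{prop}\label{prop_symm}
Assume that $\codim U\le\Delta(\kappa)$ and $\codim T\le\sum_i\Delta(d_i)$. For every symmetrizer $(q,q^*)$ on $(U,T)$, there are linear forms $P$ and $Q\ne0$ such that
$$Q\,q^*(u)=P\,u\quad\text{in }M_1,\qquad\text{for all }u\in T.$$
\end{prop}

\begin{proof}
Both codimensions are $O(H/d)$ by \eqref{eq_small}. Let $Z_e$ be as in Proposition \ref{prop_error}. Multiplying \eqref{eq_symm} by forms of degree $e$, we see that for $a,a'\in U$ and $g,g'\in A_e$,
\begin{equation}\label{eq_almost}
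ga=g'a'\quad\Longrightarrow\quad g\,q(a)-g'q(a')\in Z_e.
\end{equation}

We now fix the parameters. Put $e=\lfloor\sqrt d\rfloor$, and let $k$ be the least integer such that $k\ge d^{1-1/(2N)}$ and $k\equiv\kappa\pmod e$. Write $j=\kappa-k=re$. Then $k=o(d)$ and $r=O(\sqrt d)$, and $h(j)$ is comparable to $H$. By \eqref{eq_h},
$$h(e)=O(H/d),\qquad h(k)=o(H),\qquad h(k)\ge d^{-\frac12+\frac1{2N}}H.$$
So Proposition \ref{prop_error} gives
\begin{equation}\label{eq_Z}
\dim Z_e=O(H/d),\qquad\dim Z_k=o(H).
\end{equation}

\smallskip
\emph{First step: $q$ preserves divisibility by $x^j$ on a large subspace.}
Let $x,w\in V$ be linearly independent, hence coprime in $A$. For $g\in A_k$ and $0\le i\le r$, put
$$a_i=g\,x^{ie}w^{(r-i)e}\in A_\kappa.$$
Let $L(x,w)\subset A_k$ be the space of those $g$ such that all the $a_i$ belong to $U$ and
$$w^eq(a_{i+1})=x^eq(a_i)\qquad(0\le i<r).$$
Note that $L(x,w)=L(w,x)$. Since $w^ea_{i+1}=x^ea_i$, the difference of the two sides lies in $Z_e$ by \eqref{eq_almost}. Therefore
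$$\codim L(x,w)\le(r+1)\codim U+r\dim Z_e=O(H/\sqrt d)=o(h(k)).$$
In particular any two of the spaces $L(x,w)$ have nonzero intersection. For $g\in L(x,w)$ we have $w^jq(a_r)=x^jq(a_0)$. So there is $\tilde g\in A_k$ such that
\begin{equation}\label{eq_tilde}
q(gx^j)=\tilde gx^j,\qquad q(gw^j)=\tilde gw^j.
\end{equation}

\smallskip
\emph{Second step: $q$ is multiplication by a rational function on a large subspace.}
By \eqref{eq_Z} and Lemma \ref{lem_diff}, there is a dense open subset $V^0\subset V\setminus\{0\}$ such that $Z_k\cap x^jA=0$ for $x\in V^0$. Let $x\in V^0$ and $g_1,g_2\in L(x,w)$. Applying \eqref{eq_almost} in degree $k$ to the relation $g_2(g_1x^j)=g_1(g_2x^j)$, we get
$$x^j(g_2\tilde g_1-g_1\tilde g_2)\in Z_k.$$
Hence $g_2\tilde g_1=g_1\tilde g_2$, and the rational function $\tau(x,w)=\tilde g/g$ does not depend on the nonzero element $g\in L(x,w)$. It does not depend on $w$ either, by \eqref{eq_tilde} and because $L(x,w)\cap L(x,w')\ne0$. Finally \eqref{eq_tilde} gives $\tau(x,w)=\tau(w,x)$ when both $x$ and $w$ lie in $V^0$. So $\tau(x,w)$ is a fixed rational function $\tau$ on $X$.

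Write $\tau=P/Q$ with $P,Q\in A_t$ coprime. Then $t\le k$. The space
$$U_0=\{a\in U\mid q(a)=\tau a\}$$
contains a nonzero multiple of $x^j$ for every $x\in V^0$. So $\dim U_0\ge h(j)$, by Lemma \ref{lem_diff} again. Every element of $U_0$ is divisible by $Q$. Thus $U_0=QE$, where $E\subset A_{\kappa-t}$ has codimension at most
$$h(\kappa)-h(j)\le k\,\Delta(\kappa)=o(H).$$

\smallskip
\emph{Third step: $q^*$ is multiplication by $\tau$ on all of $T$.}
Let $u\in T$. Applying \eqref{eq_symm} to the elements of $QE$, we see that $Pu-Qq^*(u)\in M_t$ is killed by $E$. By Proposition \ref{prop_nondeg},
\begin{equation}\label{eq_PQ}
Pu=Q\,q^*(u)\quad\text{in }M_t.
\end{equation}

\smallskip
\emph{Fourth step: $t\le1$.}
Suppose that $t\ge2$. Let $\bar F=F/QF$, and let $\bar T\subset\bar F_0$ be the image of the preimage of $T$ in $F_0$. Multiplication by $P$ is injective on $\bar F$. By \eqref{eq_PQ} it sends $\bar T$ into the image of $J_t$, which is a quotient of $(A/(Q))_{t+1}^N$. Since $\dim\bar F_0\le\codim T+\dim\bar T$, we obtain
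$$\sum_i\bigl(h(d_i)-h(d_i-t)\bigr)\le\sum_i\Delta(d_i)+N\bigl(h(t+1)-h(1)\bigr).$$
Subtract $\sum_i\Delta(d_i)$ from both sides. All the terms on the left remain nonnegative, and keeping only the term $i=c$ gives
$$(t-1)\,\Delta(d-t+1)\le h(d-1)-h(d-t)\le Nt\,\Delta(t+1).$$
But $t=o(d)$, so $\Delta(t+1)=o(\Delta(d-t+1))$ by \eqref{eq_delta}. This is a contradiction.

If $t=1$, then \eqref{eq_PQ} is the assertion. If $t=0$, we multiply it by a nonzero linear form.
\end{proof}

\section{The Torelli theorem for complete intersections of high degree}

We first prove a variational statement, which uses only the map \eqref{eq_mult}. Objects attached to a second complete intersection $X'$, with equations $f'\in W$, carry a prime.

\begin{thm}\label{thm_var}
Let $d_c$ be large enough with respect to $N$, let $f$ be admissible, and let $X'$ be any smooth complete intersection of the same type as $X$. Assume that there are isomorphisms
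$$\theta_A:A'_\kappa\to A_\kappa,\qquad\theta:M'_0\to M_0$$
such that $\theta_A\otimes\theta$ sends the kernel of \eqref{eq_mult} for $X'$ into the kernel of \eqref{eq_mult} for $X$. Then $X'$ and $X$ are projectively equivalent.
\end{thm}

\begin{proof}
\emph{First step: the linear forms.}
For every nonzero $\ell\in V$, the subspace $\ell M'_{-1}\subset M'_0$ has codimension at most $\dim(F'/\ell F')_0=\sum_i\Delta(d_i)$. Since $\dim M'_0\ge H-N^2$, it is nonzero by \eqref{eq_small}. Fix a nonzero $\ell_0\in V$ and put
$$U=\theta_A(\ell_0A'_{\kappa-1}),\qquad T=\theta(\ell_0M'_{-1}).$$
These subspaces satisfy the hypotheses of Proposition \ref{prop_symm}. For $\ell\in V$, $a\in A'_{\kappa-1}$ and $m\in M'_{-1}$, the tensor $\ell a\otimes\ell_0m-\ell_0a\otimes\ell m$ lies in the kernel of \eqref{eq_mult} for $X'$. Hence
$$\theta_A(\ell a)\,\theta(\ell_0m)=\theta_A(\ell_0a)\,\theta(\ell m).$$
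If $\ell_0m=0$, this shows that $U$ kills $\theta(\ell m)$, so $\theta(\ell m)=0$ by Proposition \ref{prop_nondeg}. The formulas
$$q_\ell\bigl(\theta_A(\ell_0a)\bigr)=\theta_A(\ell a),\qquad q^*_\ell\bigl(\theta(\ell_0m)\bigr)=\theta(\ell m)$$
therefore define a symmetrizer on $(U,T)$.

Proposition \ref{prop_symm} attaches to it a ratio of linear forms $\tau_\ell$. As $T\ne0$, clearing denominators and using Proposition \ref{prop_torsion}(a) shows that $\tau_\ell$ is unique and depends linearly on $\ell$. Two nonconstant functions $\tau_\ell$ have proportional denominators, since otherwise their sum would have two distinct hyperplane sections as poles. Hence $\tau_\ell=\varphi(\ell)/Q$ for a fixed linear form $Q\neq0$ and a linear map $\varphi:V\to V$. By Proposition \ref{prop_torsion}(a) again,
$$Q\,\theta(\ell m)=\varphi(\ell)\,\theta(\ell_0m)\qquad(\ell\in V,\ m\in M'_{-1}).$$
If $\varphi(\ell)=0$, then $\ell M'_{-1}=0$, so $\ell=0$. Thus $\varphi$ is invertible, and after a change of coordinates on $X'$ we may assume that it is the identity. Cancelling $Q$ once more, we find that $\theta_0=\theta$ satisfies the case $b=0$ of the relation
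\begin{equation}\label{eq_comm}
w\,\theta_b(xm)=x\,\theta_b(wm)\qquad(x,w\in V,\ m\in M'_{b-1}).
\end{equation}

\smallskip
\emph{Second step: the Jacobian modules.}
Let $b\le0$ and suppose that $\theta_b:M'_b\to M_b$ satisfies \eqref{eq_comm}. By Proposition \ref{prop_torsion}, for each $m\in M'_{b-1}$ there is a unique element $\theta_{b-1}(m)\in M_{b-1}$ with $\theta_b(x_1m)=x_1\theta_{b-1}(m)$. Applying \eqref{eq_comm} with $w=x_1$ and cancelling $x_1$, we get
$$\theta_b(xm)=x\,\theta_{b-1}(m)\qquad\text{for all }x\in V.$$
It follows that $\theta_{b-1}$ also satisfies \eqref{eq_comm}. We obtain in this way linear maps $\theta_b$ for all $b\le0$, compatible with multiplication by $V$.

They are injective. Indeed $\theta_b(m)=0$ implies $S_{-b}\,m=0$, and then $m=0$ by Lemma \ref{lem_socle} for $X'$. For $b\le-2$ the spaces $M'_b=F'_b$ and $M_b=F_b$ have the same dimension, so $\theta_b$ is bijective.

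Let $\mathbf F=\bigoplus_iS(d_i)$, so that $W=\mathbf F_0$. Define a graded endomorphism $\Phi$ of $\mathbf F$ by sending $y_i$ to a lift of $\theta_{-d_i}(y'_i)$. It induces $\theta_b$ in each degree $b\le0$. Since $\theta_{-d_i}$ is onto, each $y_i$ lies in $\Phi(\mathbf F)+(f_1,\dots,f_c)\mathbf F$. By Nakayama's lemma $\Phi$ is surjective, hence an automorphism. In degree $0$ we get
\begin{equation}\label{eq_kernels}
\Phi\bigl(\ker(W\to M'_0)\bigr)=\ker(W\to M_0).
\end{equation}

\smallskip
\emph{Third step: the equations.}
We conclude as in \cite{Do}. Let $G$ be the semidirect product of $\mathrm{GL}(V)$ and the group of graded automorphisms of $\mathbf F$, and let $\mathfrak g$ be its Lie algebra. The group $G$ acts linearly on $W$, and points of the same orbit define projectively equivalent varieties. The tangent space $\mathfrak gf$ to the orbit of $f$ is $\ker(W\to M_0)$. So \eqref{eq_kernels} says that $\mathfrak gf''=\mathfrak gf$, where $f''=\Phi(f')$.

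This space contains $f$ and $f''$. For $f_s=(1-s)f+sf''$ we have $\mathfrak gf_s\subset\mathfrak gf$, with equality for $s$ in a cofinite subset of $\C$ containing $0$ and $1$. Mather's lemma \cite[Lemma 3.1]{Ma} states that a connected submanifold which is everywhere tangent to the orbits, and along which they have constant dimension, lies in one orbit. Hence $f''\in Gf$, and $f'\in Gf$.
\end{proof}

The passage to the generic Torelli theorem follows the usual lines, see \cite{CDT} and \cite{Vo}.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Choose $d_0(N)>N$ so large that Theorem \ref{thm_var} applies and a very general $f$ is admissible. Let $\mathcal U\subset W$ be the open set of equations of smooth complete intersections. For $f\in\mathcal U$ the canonical bundle is ample, so $H^0(T_X)=0$ and $\dim J_0=N^2-1$. Thus $\dim M_0$ is constant on $\mathcal U$. Moreover $M_0\to\operatorname{Hom}(A_\kappa,M_\kappa)$ is injective, by Lemma \ref{lem_socle}.

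Consider the triples $(f,f',\psi)$, where $f,f'\in\mathcal U$ and $\psi:H^n(X',\Q)_\prim\to H^n(X,\Q)_\prim$ is an isomorphism of Hodge structures. By the theorem of Cattani, Deligne and Kaplan on the algebraicity of the locus of Hodge classes \cite{CDK}, they form a countable union of irreducible algebraic varieties $\Gamma$ over $\mathcal U\times\mathcal U$. If $f$ is very general, any $\Gamma$ containing a triple $(f,f',\psi)$ dominates the first factor. It is therefore enough to prove that $X\simeq X'$ at every point of such a $\Gamma$.

At a very general point of $\Gamma$, the equation $f$ is admissible, $\Gamma$ is smooth, and the first projection is a submersion. Let $(u,u')\in M_0\times M'_0$ be the Kodaira--Spencer classes of a tangent vector to $\Gamma$. Since $\psi$ is flat along $\Gamma$ and preserves the Hodge filtrations, we have
$$\psi(a\,u')=\psi(a)\,u\qquad\text{for all }a\in A'_\kappa=H^{n,0}(X').$$
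Thus $u=0$ if and only if $u'=0$. Every $u\in M_0$ occurs, and $\dim M_0=\dim M_0'$. So these pairs form the graph of an isomorphism $\theta:M'_0\to M_0$. Together with $\theta_A=\psi|_{A'_\kappa}$, it satisfies the hypothesis of Theorem \ref{thm_var}.

Hence $X\simeq X'$ on a dense subset of $\Gamma$. By the theorem of Matsusaka and Mumford \cite{MM}, the locus where the fibres of two smooth families of canonically polarized varieties are isomorphic is closed. So $X\simeq X'$ at every point of $\Gamma$.
\end{proof}

\end{document}
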